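# The Iwaniec–Šverák problem in space: the exact range for openness and discreteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$ and $p,q\ge1$. We prove that a non-constant $W^{1,n}_{\rm loc}$ mapping of finite distortion, with inner distortion in $L^p_{\rm loc}$ and outer distortion in $L^q_{\rm loc}$, is open and discrete if $1/p+1/q<n/(n-1)$. For every other pair $(p,q)$ we construct a Lipschitz counterexample that is neither open nor discrete. In particular, the openness part of the Iwaniec–Šverák conjecture is false in every dimension $n\ge 3$, and the critical exponent for the inner distortion is $n-1$ rather than the conjectured value $1$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a domain. A map $f\in W^{1,n}_{\rm loc}(\Omega,\mathbb R^n)$ has *finite distortion* if $J_f\ge0$ a.e. and $Df=0$ a.e. on $\{J_f=0\}$. Such a map has a continuous representative [VG], which we always use. If $\lambda_1\ge\dots\ge\lambda_n$ are the singular values of $Df$, the *outer* and *inner distortions* are
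$$K_O=\frac{|Df|^n}{J_f}=\frac{\lambda_1^n}{J_f},\qquad K_I=\frac{|\operatorname{adj}Df|^n}{J_f^{n-1}}=\frac{J_f}{\lambda_n^n}.$$
Both are set equal to $1$ where $J_f=0$. They satisfy $K_I\le K_O^{n-1}$ and $K_O\le K_I^{n-1}$.

Reshetnyak [Re] proved that non-constant maps of bounded distortion are open and discrete. Iwaniec and Šverák [IS] showed that in the plane $K_O\in L^1_{\rm loc}$ suffices. Meier and Rajala [MR] extended this theorem to arbitrary metric surfaces.

In higher dimensions the problem has remained open even for Euclidean domains. Iwaniec and Šverák conjectured that $K_O\in L^{n-1}_{\rm loc}$ suffices. Iwaniec and Martin [IM, Conjecture 6.5.1] conjectured that even $K_I\in L^1_{\rm loc}$ does. The best previous results for $n\ge3$ are the following.

* Villamor and Manfredi [VM], following Heinonen and Koskela [HeK], proved openness and discreteness when $K_O\in L^q_{\rm loc}$ with $q>n-1$. Ball's example [Ba] rules out $q<n-1$.
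* Rajala [Ra1] proved the same when $K_O\in L^{n-1}_{\rm loc}$ and $K_I\in L^p_{\rm loc}$ for some $p>1$. In terms of $K_I$ alone, this requires $p\ge(n-1)^2$.
* Hencl and Rajala [HR] constructed a map with $K_O\in L^{n-1}$ that is not discrete.
* Endpoint results hold under extra hypotheses, such as quasi-lightness [HM, Ra2] or injectivity almost everywhere [DS].

Two questions remained. Does $K_O\in L^{n-1}_{\rm loc}$ imply *openness* (see [DS, §1.2])? Does $K_I\in L^p_{\rm loc}$ for some $p>1$ imply openness and discreteness (see [KO, §7])? We answer both and determine the exact range of exponents.

**Theorem 1.** *Let $n\ge3$ and $1\le p,q\le\infty$.*

**(a)** *Suppose that*
$$\frac1p+\frac1q<\frac n{n-1}.\tag{1.1}$$
*Then every non-constant $f\in W^{1,n}_{\rm loc}(\Omega,\mathbb R^n)$ of finite distortion with $K_I\in L^p_{\rm loc}$ and $K_O\in L^q_{\rm loc}$ is open and discrete.*

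**(b)** *Suppose that (1.1) fails. Then there are a ball $B\subset\mathbb R^n$ and a Lipschitz map $f:B\to\mathbb R^n$, with $J_f>0$ a.e., $K_I\in L^p(B)$ and $K_O\in L^q(B)$, such that $f$ maps a diameter of $B$ to $0$ and $0$ is not an interior point of $f(B)$. Thus $f$ is neither open nor discrete.*

**Corollary 2.** *For non-constant $W^{1,n}_{\rm loc}$ mappings of finite distortion in dimension $n\ge3$:*

1. *$K_O\in L^{n-1}$ does not imply openness.*
2. *$K_I\in L^p_{\rm loc}$ implies openness if and only if $p>n-1$. The same holds for discreteness.*
3. *$K_I,K_O\in L^2_{\rm loc}$ implies openness and discreteness, whatever the dimension.*

To deduce this, take the exponent pairs $(1,n-1)$, $(p,1)$ and $(2,2)$, using $K_O\le K_I^{n-1}$ in item 2.

Section 2 proves (a). As in [MR], the proof rests on estimates for the average multiplicity of $f$ near a value with a non-trivial fibre component. We start from the Caccioppoli inequality of [VM, OZ]. We then use the Sobolev inequality on well-chosen spheres, an idea taken from the work of Bella and Schäffner on non-uniformly elliptic equations [BS1, BS2], where the relation (1.1) also appears.

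Section 3 gives a short explicit example for item 1 of the corollary, and Section 4 completes the proof of (b). Like the example in [HR], our maps collapse a segment. We make them also omit a sequence of values converging to the image of that segment. We use versions of the Zorich map [Zo] and of Lattès maps [Ma].

## 2. Proof of Theorem 1(a)

We use three standard facts; see [HK]. First, $f$ satisfies Lusin's condition (N). Hence, for Borel functions $\phi\ge0$,
$$\int\phi J_f\,dx=\int\sum_{x\in f^{-1}(y)}\phi(x)\,dy.\tag{2.1}$$
Second, for $C^1$ vector fields $V$ and compactly supported Lipschitz functions $\zeta$,
$$\int\zeta\,(\operatorname{div}V)(f)\,J_f=-\int\langle \operatorname{adj}Df\;V(f),\nabla\zeta\rangle.\tag{2.2}$$
Third, $f$ is sense-preserving. By the Titus–Young theorem [TY], it is therefore open and discrete if all its fibres are totally disconnected.

We may assume $1<p<\infty$ and $q<\infty$. Indeed, if $p=1$, then $q>n-1$, and $K_I\le K_O^{n-1}$ allows us to increase $p$. Infinite exponents can be lowered.

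Suppose that some fibre, say $Z=f^{-1}(0)$, has a component with more than one point. This component has a boundary point $x_0\in\Omega$, and $x_0$ is not interior to $Z$. Write $B_r$ and $S_r$ for the balls and spheres centred at $x_0$. Choose $R$ so small that $\overline B_R\subset\Omega$, that $|f|<1/e$ on $\overline B_R$, and that every $S_r$ with $r<R$ meets $Z$. On $B_R$ put
$$u=\log(1/|f|)\in(1,\infty].$$
The set $B_R\setminus Z$ contains a ball. So there are $0<a<a'<b<R$, $T_0>1$ and $c_0>0$ with
$$S_r\cap Z\ne\emptyset,\qquad \mathcal H^{n-1}(S_r\cap\{u\le T_0\})\ge c_0\qquad(a\le r\le b).\tag{2.3}$$
Define
$$w=\frac{J_f}{|f|^nu^n}\quad(w=0\text{ on }Z),\qquad W(r,T)=\int_{B_r\cap\{u>T\}}w.$$
The next two propositions contradict each other, which proves (a). Constants may depend on $f$ and on the choices above.

**Proposition 3.** *For large $T$, we have $W(a',T)\ge c\,T^{-(n-1)+1/(n-1)}$ with $c>0$.*

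**Proposition 4.** *For every $\sigma<n-1$, we have $W(a',T)=O(T^{-\sigma})$ as $T\to\infty$.*

### Proof of Proposition 3

Let $\eta\ge0$ be Lipschitz with compact support in $B_R$, and put $\nu(y)=\sum_{x\in f^{-1}(y)}\eta(x)^n$. By (2.1) and (2.2), $\nu\in W^{1,1}(\mathbb R^n)$ and
$$\nabla\nu(y)=\sum_{x\in f^{-1}(y)}Df(x)^{-T}\nabla(\eta^n)(x).$$
Hölder's inequality for this sum gives
$$|\nabla\nu|\le n\,\nu^{(n-1)/n}\Big(\sum|Df^{-1}|^n|\nabla\eta|^n\Big)^{1/n}.$$
Apply the chain rule to $(\nu+\delta)^{1/n}$, let $\delta\to0$, and use (2.1). This shows that $h=\nu^{1/n}\in W^{1,n}(\mathbb R^n)$ and $\int|\nabla h|^n\le\int K_I|\nabla\eta|^n$. Morrey's inequality on the $(n-1)$-dimensional spheres $\Sigma_s=\{|y|=e^{-s}\}$ now yields
$$\int_{\mathbb R}\big(\operatorname*{ess\,osc}_{\Sigma_s}h\big)^n\,ds\le C\int K_I|\nabla\eta|^n.\tag{2.4}$$

Divide $B_{a'}\setminus B_a$ into $N$ concentric shells $A_i$ of equal width, and let $A_i'$ be the open middle third of $A_i$. Choose $0\le\eta_i\le1$ supported in $A_i$, with $\eta_i=1$ on $A_i'$ and $|\nabla\eta_i|\le CN$. Let $\nu_i$ and $h_i$ be the corresponding functions.

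We claim that $\operatorname{ess\,sup}_{\Sigma_s}h_i\ge1$ for a.e. $s>T_0$. Let $E\subset(T_0,\infty)$ be a compact set on which this fails. Since $\nu_i\ge1$ on $f(A_i')$, (2.1) gives $J_f=0$, and hence $Df=0$, a.e. on $A_i'\cap\{u\in E\}$. The function $x\mapsto|E\cap(0,u(x))|$ is a Lipschitz function of $|f|$, and its gradient thus vanishes a.e. on the connected set $A_i'$. So it is constant there. By (2.3) it takes both values $0$ and $|E|$. Hence $|E|=0$, proving the claim.

By the claim and (2.4), $h_i\ge1/2$ a.e. on $\Sigma_s$ for all $s>T_0$ outside a set of measure at most $CN^n\int_{A_i}K_I$. For $T>T_0$ we obtain
$$(2T)^nW(a',T)\ge\sum_{i=1}^N\int_{e^{-2T}<|y|<e^{-T}}\frac{\nu_i(y)}{|y|^n}\,dy\ge c\,(NT-CN^n).$$
Take $N=\lfloor(T/2C)^{1/(n-1)}\rfloor$. ∎

### Proof of Proposition 4

Put $F=K_I^{1/n}w^{(n-1)/n}$, so that $|\operatorname{adj}Df|\,|f|^{1-n}=u^{n-1}F$ a.e. off $Z$.

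**Step 1: an energy inequality.** Let $\beta:[0,\infty)\to[0,1]$ be continuous with bounded support, and let $\Psi(s)=\int_s^\infty\beta(t)t^{-n}dt$. Apply (2.2) with $V(y)=\Psi(\log(1/|y|))\,y/|y|^n$, which vanishes near $0$. This gives
$$\int\zeta\,\beta(u)\,w\le\int|\nabla\zeta|\,u^{n-1}\Psi(u)\,F.\tag{2.5}$$
If $\beta$ is non-increasing, then $s^{n-1}\Psi(s)\le\beta(s)\le\beta(s)^{(n-1)/n}$. Taking $\zeta=\eta^n$ and using Hölder's inequality, we get
$$\int\eta^n\beta(u)w\le n^n\int K_I|\nabla\eta|^n.$$
Letting $\beta\uparrow1$ shows that $w$ and $F$ are locally integrable in $B_R$.

Next let $\beta\uparrow\mathbf 1_{(T,\infty)}$ in (2.5), noting that $\Psi(s)\le\max(s,T)^{1-n}$. Then let $\zeta$ tend to $\mathbf 1_{B_r}$ through radial cut-off functions. For a.e. $r<R$ we obtain
$$W(r,T)\le\int_{S_r}\min(1,u/T)^{n-1}F.\tag{2.6}$$

From now on, the levels $T$ and $L$ belong to $\{2^iT_0:i\ge0\}$. By Fubini's theorem, dominated convergence and Egorov's theorem, there is a set $\mathcal R\subset(a',b)$ of positive measure such that the following hold for $r\in\mathcal R$:

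* $f|_{S_r}\in W^{1,n}(S_r)$, with tangential differential induced by $Df$.
* For all levels $T$, (2.6) holds and $\partial_rW(r,T)=\int_{S_r\cap\{u>T\}}w$.
* $\|K_I\|_{L^p(S_r)}+\|K_O\|_{L^q(S_r)}\le C$.
* $\int_{S_r}\min(2,u/L)^{n-1}F\le\varepsilon_L$, where $\varepsilon_L$ is independent of $r$ and tends to $0$ as $L\to\infty$.

**Step 2: a gain on good spheres.** Let $\alpha=nq/(q+1)$ and $p'=p/(p-1)$. Condition (1.1) says exactly that
$$\frac1\alpha-\frac1{n-1}<\frac1{np'}.$$
So $W^{1,\alpha}(S_r)$ embeds in $L^{\kappa np'}(S_r)$ for all $\kappa>1$ close to $1$.

Let $r\in\mathcal R$ and $\phi=\min(\log2,\log^+(u/T))$. By (2.3), $\phi$ vanishes on a subset of $S_r$ of measure at least $c_0$. Also $|\nabla\phi|\le(K_Ow)^{1/n}\mathbf 1_{\{u>T\}}$. The Sobolev–Poincaré and Hölder inequalities give
$$\mathcal H^{n-1}(S_r\cap\{u>2T\})^{1/(\kappa np')}\le C\|\nabla\phi\|_{L^\alpha(S_r)}\le C\big(\partial_rW(r,T)\big)^{1/n}.$$
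Hence $\int_{S_r\cap\{u>2T\}}K_I\le C(\partial_rW(r,T))^\kappa$. One more application of Hölder's inequality gives
$$\int_{S_r\cap\{u>2T\}}F\le C\big(\partial_rW(r,T)\big)^\chi,\qquad \chi=\frac{\kappa+n-1}{n}>1.\tag{2.7}$$
Since $\chi$ can be taken arbitrarily close to $1$, it suffices to treat $\sigma=(n-1)/\chi$.

**Step 3: iteration.** For a level $L$, put $Y_k(r)=\sum_{j=0}^k2^{\sigma j}W(r,2^jL)$. For $k\ge1$,
$$\min(2^k,u/L)^{n-1}\le\min(2,u/L)^{n-1}+\sum_{j=1}^{k-1}2^{(j+1)(n-1)}\mathbf 1_{\{u>2^jL\}}.$$
So (2.6) and (2.7) imply, for $r\in\mathcal R$,
$$2^{k(n-1)}W(r,2^kL)\le\varepsilon_L+C\sum_{j=0}^{k-2}\big(2^{\sigma j}\partial_rW(r,2^jL)\big)^\chi\le\varepsilon_L+C\,Y_{k-1}'(r)^\chi.\tag{2.8}$$

Choose $b=r_0>r_1>\dots>a'$ with $|\mathcal R\cap(r_k,r_{k-1})|=|\mathcal R|/(k(k+1))$, and let $y_k=Y_k(r_k)$. Some $r\in\mathcal R\cap(r_k,r_{k-1})$ satisfies $Y_{k-1}'(r)\le k(k+1)y_{k-1}/|\mathcal R|$. Using (2.8) at this radius, and the monotonicity of $W$ in $r$, we get
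$$y_k\le y_{k-1}+c_k(\varepsilon_L+y_{k-1}^\chi),\qquad c_k=Ck^{2\chi}2^{-k(n-1-\sigma)}.$$
The sum $A=\sum c_k$ is finite and independent of $L$.

Choose $\delta>0$ with $A\delta^\chi\le\delta/3$. Then choose $L$ with $A\varepsilon_L\le\delta/3$ and $y_0=W(b,L)\le\delta/3$. By induction, $y_k\le\delta$ for all $k$. Thus $W(a',2^kL)\le\delta2^{-\sigma k}$, and monotonicity in $T$ finishes the proof. ∎

## 3. A non-open map with $K_O\in L^{n-1}$

From now on $m=n-1\ge2$. If (1.1) fails, then $q\le m$, and we may increase $p$ until equality holds. So it suffices to prove (b) for
$$p=\frac m{m-c(m-1)},\qquad q=\frac m{1+c(m-1)},\qquad 0\le c\le1.\tag{3.1}$$
This section treats $c=0$.

On $\mathbb R^k\times\mathbb R$ we use the norm $\|(z,x)\|=\max_i|z_i|+|x|$. Points of $\mathbb R^m$ are written $X=(z,x)$, with $z\in\mathbb R^{m-1}$. A formula such as $|dg|\approx|dX|+\rho|d\tau|$ means that, at almost every point, the two sides are comparable on all tangent vectors, with uniform constants.

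### 3.1. Maps that omit prescribed points

Let $\operatorname{Sin}$ be the $4$-periodic function equal to $\tau$ on $[-1,1]$ and to $2-\tau$ on $[1,3]$. Let $\operatorname{Cos}\tau=\operatorname{Sin}(\tau+1)$. Then $|\operatorname{Sin}|+|\operatorname{Cos}|=1$, and almost everywhere
$$\operatorname{Sin}'=\operatorname{sgn}\operatorname{Cos},\qquad \operatorname{Cos}'=-\operatorname{sgn}\operatorname{Sin}.$$
Put $a\diamond b=\operatorname{sgn}(ab)\min(|a|,|b|)$. This operation is Lipschitz, commutative and associative.

Call $\rho:\mathbb R^m\to[0,\infty)$ a *gauge* if it is $2$-Lipschitz for $\|\cdot\|$ and $\operatorname{sgn}(x)\,\partial_x\rho\ge1$ a.e. In particular $\rho\ge|x|$. For $\tau\in\mathbb R$ and $s>0$, and with $\rho=\rho(X)$, define
$$g_\rho(X,\tau)=\big(z,\ \rho\operatorname{Sin}\tau,\ x\diamond(\rho\operatorname{Cos}\tau)\big),$$
$$G_\rho(X,s)=\begin{cases}g_\rho\big(X,\log(\rho/s)\big),&s\le\rho,\\ (z,\ \rho-s,\ x),&s\ge\rho.\end{cases}$$
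The two formulas agree when $s=\rho$. Both maps are locally Lipschitz, with values in $\mathbb R^n$.

**Lemma 5.** *Let $\rho$ be a gauge.*

1. *$J_{g_\rho}\le-\rho$ a.e., and $|dg_\rho|\approx|dX|+\rho|d\tau|$.*
2. *$J_{G_\rho}\ge\max(\rho,s)/s$ a.e., and $|dG_\rho|\approx|dX|+\max(\rho,s)|d\log s|$.*
3. *Suppose $\rho(z_0,0)=0$. Then $g_\rho(X,\tau)\ne(z_0,0,0)$ whenever $\rho(X)>0$, and $G_\rho$ omits $(z_0,0,0)$.*
4. *$\|g_\rho(X,\tau)\|\ge\|X\|/2$.*

*Proof.* (1) Since $z$ is preserved, the Jacobian is a $2\times2$ determinant in the variables $(x,\tau)$. Where $|x|<\rho|\operatorname{Cos}\tau|$, the last component is $x\operatorname{sgn}\operatorname{Cos}\tau$, and the determinant is $-\rho$. Where $|x|>\rho|\operatorname{Cos}\tau|$, the last component is $\operatorname{sgn}(x)\rho\operatorname{Cos}\tau$, and the determinant is
$$\operatorname{sgn}(x)\,\rho\,\partial_x\rho\,(\operatorname{Sin}\cdot\operatorname{Cos}'-\operatorname{Sin}'\cdot\operatorname{Cos})=-\rho\,|\partial_x\rho|.$$
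The upper bound for $|dg_\rho|$ is clear. Together with the determinant bound, it gives the lower bound.

(2) For $s<\rho$ this follows from (1). For $s>\rho$ the differential is bounded and has determinant $1$.

(3) Suppose $g_\rho(X,\tau)=(z_0,0,0)$ and $\rho(X)>0$. Then $z=z_0$ and $\operatorname{Sin}\tau=0$. So $|\operatorname{Cos}\tau|=1$, which forces $x=0$. This contradicts $\rho(X)>0$. For $G_\rho$, it remains to note that $\rho-s\neq0$ when $s>\rho$.

(4) The norm is at least $\max|z_i|$. It is also at least $\rho|\operatorname{Sin}\tau|+\min(|x|,\rho|\operatorname{Cos}\tau|)\ge|x|$. ∎

### 3.2. The example

Let $X_j=(e^{-j^2},0,\dots,0)\in\mathbb R^m$ for $j\ge2$. Let $\rho$ be the $\|\cdot\|$-distance to $\{0,X_2,X_3,\dots\}$. Since $m\ge2$, this set lies in $\{x=0\}$, so $\rho$ is a gauge. For $|X|<1/e$ and $0<t<1$, define
$$\boxed{\,f(X,t)=G_\rho\big(X,\ |X|^{2-t}\big)\ \ (X\ne0),\qquad f(0,t)=0.\,}$$

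Put $s=|X|^{2-t}$. Then
$$\max(\rho,s)\le C|X|,\qquad |d\log s|\le\frac{2|dX|}{|X|}+\log\frac1{|X|}\,|dt|.$$
By Lemma 5(2), $Df$ is bounded off the axis $\{X=0\}$. Also $|f|\le C|X|$, so $f$ is Lipschitz. Since $\partial_ts=s\log(1/|X|)$, the same lemma gives
$$J_f\ge\max(\rho,|X|^2)\log(1/|X|)>0\quad\text{a.e.}$$

We check that $J_f^{-m}$ is integrable. Outside the balls $B(X_j,|X_j|/2)$ we have $\rho\approx|X|$. This region contributes at most
$$C\int_0^{1/e}\frac{dr}{r\log^m(1/r)}<\infty.$$
On the $j$-th ball, $\rho\approx|X-X_j|$ and $\log(1/|X|)\approx j^2$. Its contribution is at most
$$Cj^{-2m}\Big(1+\int_{|X_j|^2}^{|X_j|}\frac{dr}r\Big)\le Cj^{2-2m},$$
which is summable. Hence $1/J_f\in L^{n-1}$. As $f$ is Lipschitz, $K_O\in L^{n-1}$ and $K_I\in L^1$.

The axis is mapped to $0$. By Lemma 5(3), $f$ omits the points $(X_j,0)$, which tend to $0$. Restricting $f$ to a ball centred on the axis proves (b) for $c=0$. ∎

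## 4. The rest of the critical line

Fix $0<c\le1$, put $\gamma=1/c$, and let $p,q$ be as in (3.1). Constants in this section depend only on $n$ and $c$. We construct the map with $J_f<0$ a.e., compute distortions using $|J_f|$, and compose with a reflection at the end.

### 4.1. A family of maps onto a sphere

Let $P^k$ be the unit sphere of $\|\cdot\|$ in $\mathbb R^{k+1}$. Define $\wp_k:\mathbb R^k\to P^k$ by
$$\wp_k(\xi)=(\operatorname{Sin}\xi_1,\dots,\operatorname{Sin}\xi_k,\ \operatorname{Cos}\xi_1\diamond\dots\diamond\operatorname{Cos}\xi_k).$$
It maps $[-1,1]^k$ bi-Lipschitzly onto the upper half of $P^k$. Reflecting $\xi$ in a hyperplane $\{\xi_i=\text{odd integer}\}$ changes only the sign of the last component. So $\wp_k$ has constant orientation, and its fibres are the orbits under products of an even number of these reflections.

For $\theta\in P^{m-1}$ let $\omega(\theta,\tau)=g_{\|\cdot\|}(\theta,\tau)$. Then
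$$\omega(\wp_{m-1}(\xi),\tau)=\wp_m(\xi,\tau),\qquad g_{\|\cdot\|}(R\theta,\tau)=R\,\omega(\theta,\tau)\quad(R>0).$$
Thus $\omega:P^{m-1}\times\mathbb R\to P^m$ has constant orientation, and $|d\omega|\approx|d\theta|+|d\tau|$.

The next lemma continuously trades stretching in $\tau$ for stretching in $\theta$.

**Lemma 6.** *There are maps $\omega_\mu:P^{m-1}\times\mathbb R\to P^m$, $\mu\ge0$, locally Lipschitz in $(\theta,\tau,\mu)$, such that $\omega_0=\omega$ and, almost everywhere,*
$$d\omega_\mu=A(d\theta,d\tau)+O(e^\mu)\,d\mu.$$
*Here both terms are tangent to $P^m$. The linear map $A$ has the same orientation as $d\omega$, and*
$$|A(d\theta,d\tau)|\approx e^\mu|d\theta|+e^{-(m-1)\mu}|d\tau|.$$

*Proof.* By the description of the fibres, the formula
$$T_i(\wp_m(\xi))=\wp_m(\xi_1,\dots,3\xi_i,\dots,\xi_m)$$
defines Lipschitz maps $T_i:P^m\to P^m$. Their differentials preserve orientation and have bounded inverses a.e. We have $T_m\omega(\theta,\tau)=\omega(\theta,3\tau)$.

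The map $\Lambda=T_1\circ\dots\circ T_m$ satisfies $\Lambda^k\wp_m(\xi)=\wp_m(3^k\xi)$. Hence $\Lambda^k$ is $C3^k$-Lipschitz, and its differential stretches all vectors by a factor $\approx3^k$, uniformly in $k$.

For $i<m$, let $R_i\in SO(n)$ interchange coordinates $i$ and $m$ and change the sign of coordinate $n$. Let $R_m$ be the identity. The sign change is induced by $\xi_1\mapsto2-\xi_1$, so it commutes with $T_m$. Therefore $T_i=R_iT_mR_i^{-1}$.

Let $SO(n)$ act on $P^m$ by $y\mapsto Ry/\|Ry\|$. Choose smooth paths $R_i^\lambda$, $0\le\lambda\le1$, from the identity to $R_i$. Let $L_\lambda$ be the composition of the $m$ maps $R_i^\lambda T_m(R_i^\lambda)^{-1}$. Then $L_0=T_m^m$ and $L_1=\Lambda$. The map $L_\lambda(y)$ is Lipschitz in $(\lambda,y)$, and $DL_\lambda$ preserves orientation and has uniformly bounded inverse a.e.

For $e^\mu=3^{k+\lambda}$, with $k\ge0$ an integer and $0\le\lambda\le1$, set
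$$\omega_\mu(\theta,\tau)=\Lambda^kL_\lambda\,\omega(\theta,3^{-m(k+1)}\tau).$$
At $\lambda=0$ this equals $\Lambda^k\omega(\theta,3^{-mk}\tau)$. At $\lambda=1$ it equals the same expression with $k+1$ in place of $k$. So the definitions match. The estimates follow from the chain rule, which applies a.e. because each factor pulls null sets back to null sets. ∎

### 4.2. Definition of the map

We choose first a small $\varepsilon\in(0,1/2)$ and then a large $u_0$. For $j\ge1$ put
$$u_j=u_0^{\exp(j^2)},\qquad I_j=[u_j-2,u_j+2],\qquad I_j'=[u_j-1,u_j+1].$$
For $u\ge u_0$ let
$$\psi=\Big|[u_0,u]\cap\bigcup_j I_j\Big|,\qquad U=u-\psi,\qquad v=\log U,\qquad \beta=\min\Big(1,\operatorname{dist}\big(u,\bigcup_j I_j'\big)\Big).$$
On $I_j$, the functions $U$ and $v$ have constant values $U_j$ and $v_j\ge e^{j^2}$. It follows that $\psi\le4\sqrt{\log v}$ everywhere. Hence, for every fixed $C$,
$$e^{C\psi}\lesssim v^{1/2}.\tag{4.1}$$
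Taking $u_0$ large, we may assume that $v$, $e^\psi$ and all constants below are at most $U^\varepsilon$.

For $0<t<\varepsilon$ put
$$r(u,t)=e^{-\psi}v^{-1}U^{-\gamma(1-t)},\qquad \tau=U^{1+(m-1)t},\qquad \mu=\beta tv.$$
The function $r$ decreases strictly to $0$ as $u\to\infty$. Our domain is
$$\Omega=\{(X,t):0<t<\varepsilon,\ \|X\|<r(u_0,t)\}.$$
Off the axis we use the coordinates $(u,t,\theta)$ given by $X=r(u,t)\theta$ with $\theta\in P^{m-1}$. Set $f=0$ on the axis, and
$$f=e^{-u}\omega_\mu(\theta,\tau)\qquad\text{if }|u-u_j|\ge1\text{ for all }j\ge1.\tag{4.2}$$

We call $\{u\in I_j\}$ the $j$-th *block*. On it, $\tau$ depends only on $t$, and $d\tau=(m-1)\tau v\,dt$. Put
$$r_j(t)=r(u_j,t),\qquad Y=X/r_j(t)=e^{u_j-u}\theta.$$
It remains to define $f$ where $1/e\le\|Y\|\le e$.

Let $\mathbf e=(1,0,\dots,0)\in\mathbb R^m$, and use the gauge $\rho(Y)=\min(\|Y\|,2\|Y-\mathbf e\|)$. Set
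$$f=e^{-u_j}g_\rho(Y,\tau)\qquad\text{if }u\in I_j'\text{ and }\|Y-\mathbf e\|\ge\tfrac14.\tag{4.3}$$
When $\|Y\|=e^{\pm1}$ we have $\rho=\|Y\|$ and $\mu=0$, so (4.3) matches (4.2).

In the remaining *tube*, write $Y=\mathbf e+\frac14e^{-k}\vartheta$ with $k\in[0,\infty]$ and $\vartheta\in P^{m-1}$. Put $b=\gamma mtv$, which is less than $\tau/2$, and define
$$\ell=\begin{cases}k,&0\le k\le b,\\ b+(k-b)(\tau-b),&b\le k\le b+1,\\ \tau+k-b-1,&k\ge b+1,\end{cases}$$
$$f=e^{-u_j}\,G_\rho\big(\mathbf e+\tfrac14e^{-\ell}\vartheta,\ \tfrac12e^{-\tau}\big).\tag{4.4}$$
At the first argument of $G_\rho$, the gauge equals $\frac12e^{-\ell}$. So (4.4) matches (4.3) at $k=0$. For $k\ge b+1$ we have
$$e^{-\ell}\vartheta=4e^{-\tau+b+1}(Y-\mathbf e),\tag{4.5}$$
so there is no singularity at $Y=\mathbf e$. Thus $f$ is locally Lipschitz off the axis.

**Omitted values.** Let $y_j=e^{-u_j}(\mathbf e,0)$. Where (4.2) applies, $\|f\|=e^{-u}\ne\|y_j\|$.

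On $\{u\in I_i'\}$ we have $\|f\|\approx e^{-u_i}$. The upper bound is clear. The lower bound follows from Lemma 5(4) outside the tube, and from the first coordinate of $f$ inside it. So $f\ne y_j$ on this set when $i\ne j$. When $i=j$, Lemma 5(3) gives the same conclusion.

Hence $f$ is continuous, maps the axis to $0$, and omits the sequence $y_j\to0$.

### 4.3. Two distortion estimates

In a block, $dX=r_j(dY+\gamma vY\,dt)$. Since $r_jv\le1$ and $v\le U$, this gives
$$|dX|+|dt|\approx r_j|dY|+|dt|,\qquad |dY|+U|dt|\approx r_j^{-1}|dX|+U|dt|.\tag{4.6}$$
We will show that every piece of $f$ is of one of the following two types. In both, $\lambda$ denotes a positive scalar function.

**Type I.** In coordinates $(\xi,t,\theta)$, with $\xi$ real and $\theta\in P^{m-1}$,
$$|dX|+|dt|\approx R(|d\xi|+|d\theta|)+|dt|,\qquad |df|\approx\lambda\big(|d\xi|+Q^{-1}|d\theta|+v|dt|\big),$$
where $Q\ge1$ and $R=e^{-\psi}v^{-1}Q^{-\gamma}$.

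Put $H=1/(Rv)=e^\psi Q^\gamma\ge Q$. Up to a common factor, the singular values of $Df$ are comparable to $1$, then $Q^{-1}$ repeated $m-1$ times, then $H^{-1}$. Therefore
$$K_O\approx HQ^{m-1}\le H^{1+c(m-1)},\qquad K_I\approx H^mQ^{1-m}=e^{c(m-1)\psi}H^{m-c(m-1)}.$$
The volume element is comparable to $R^m\,d\xi\,dt\,d\theta$. By (3.1) and (4.1),
$$(K_I^p+K_O^q)\,dX\,dt\lesssim v^{1/2-m}\,d\xi\,dt\,d\theta.\tag{4.7}$$

**Type II.** The piece lies in a block, and $|df|$ is comparable to $\lambda(|dY|+U|dt|)$ up to a factor $U^{C\varepsilon}$.

By (4.6), the singular values are then $\lambda U^\gamma$ repeated $m$ times, and $\lambda U$, up to factors $U^{C\varepsilon}$. So
$$K_O\le U^{\gamma-1+C\varepsilon},\qquad K_I\le U^{m(\gamma-1)+C\varepsilon}.$$
The block has volume at most $U^{-m\gamma+C\varepsilon}$. From (3.1),
$$q(\gamma-1)-m\gamma\le-m,\qquad pm(\gamma-1)-m\gamma=-p\le-1.$$
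Thus, if $\varepsilon$ is small in terms of $n$ and $c$, a Type II piece of the $j$-th block satisfies
$$\int(K_I^p+K_O^q)\le U_j^{-1/2}.\tag{4.8}$$

### 4.4. Verification on each piece

In regions (i) and (ii) below, $(u,t)\mapsto(\tau,\mu)$ is a local diffeomorphism. So Lemma 6 gives, almost everywhere,
$$e^u\,df=-\omega_\mu\,du+A(d\theta,d\tau)+O(e^\mu)\,d\mu.\tag{4.9}$$
The vector $\omega_\mu$ is uniformly transversal to $P^m$, and the other two terms are tangent to it.

If the last term is dropped, (4.9) has the same orientation as the differential of $e^{-u}\omega(\theta,\tau)=g_{\|\cdot\|}(e^{-u}\theta,\tau)$. In the variables $(X,t)$ this orientation is negative, by Lemma 5(1) and because $\partial_ur<0<\partial_t\tau$.

**(i) Outside the blocks.** Here $du=U\,dv$, $e^\mu=U^t$, $d\mu=t\,dv+v\,dt$, and
$$e^{-(m-1)\mu}d\tau=U\big(dv+(m-1)\,d\mu\big).$$
The sum of the first two terms of (4.9) therefore has length comparable to
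$$U|dv|+U^t|d\theta|+Uv|dt|.$$
The last term has relative size $O(U^{\varepsilon-1})$. So it affects neither this estimate nor the orientation.

In the source,
$$d\log r=-\big(\gamma(1-t)+1/v\big)\,dv+\gamma v\,dt,\qquad rv\le1.$$
Hence $|dX|+|dt|\approx r(|dv|+|d\theta|)+|dt|$. This piece is of Type I, with $\xi=v$, $R=r$, $Q=U^{1-t}$ and $\lambda=e^{-u}U$.

**(ii) The layers $1<|u-u_j|<2$.** Here $d\mu=\pm tv\,du+\beta v\,dt$ and $1\le e^\mu\le U^t$. Moreover,
$$Uv|dt|\le e^{-(m-1)\mu}|d\tau|\le U^{1+C\varepsilon}|dt|.$$
On vectors with $du=0$, the last term of (4.9) is thus a perturbation of $A$ of relative size $O(U^{\varepsilon-1})$. The coefficient of $du$ is $-\omega_\mu$ plus a tangent vector of length at most $U^{C\varepsilon}$.

So the differential is block triangular with respect to the radial and tangential directions, and its orientation is negative. Up to a factor $U^{C\varepsilon}$, the length $e^u|df|$ is comparable to $|du|+|d\theta|+U|dt|$. Since $|dY|\approx|du|+|d\theta|$, this piece is of Type II.

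**(iii) The region (4.3).** Here $\rho\approx1$. Lemma 5(1) gives $J_f<0$ and $|df|\approx e^{-u_j}(|dY|+\tau v|dt|)$. This piece is of Type II.

**(iv) The tube.** We have $\partial_k\ell>0$, and $e^{-\tau}$ is a decreasing function of $t$ alone. So Lemma 5(2) gives $J_f<0$ and
$$|df|\approx e^{-u_j}\Big(|d(e^{-\ell}\vartheta)|+\max(e^{-\ell},e^{-\tau})\,\tau v\,|dt|\Big).$$
Note that $e^b\le U^{\gamma m\varepsilon}$. There are three cases.

* For $k<b$, we get $|df|\approx e^{-u_j}(|dY|+e^{-k}\tau v|dt|)$. This is Type II.

* For $k>b+1$, (4.5) gives $d(e^{-\ell}\vartheta)=4e^{-\tau+b+1}dY+O(e^{-\tau}\tau v)\,dt$. Hence $|df|\approx e^{-u_j-\tau}(e^b|dY|+\tau v|dt|)$. This is Type II.

* For $b<k<b+1$, we have $\ell\le\tau$ and $d\ell=(\tau-b)\,dk+O(\tau v)\,dt$. Hence
$$|df|\approx e^{-u_j-\ell}\,\tau\,\big(|dk|+\tau^{-1}|d\vartheta|+v|dt|\big).$$
By (4.6), $|dX|+|dt|\approx R(|dk|+|d\vartheta|)+|dt|$, where $R=r_je^{-b}=e^{-\psi(u_j)}v^{-1}\tau^{-\gamma}$. This is Type I in the coordinates $(k,t,\vartheta)$, with $Q=\tau$ and with $\psi$ evaluated at $u_j$.

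### 4.5. Conclusion

The pieces above cover $\Omega$ up to a null set, and $J_f<0$ a.e. on each of them. By (4.7) and (4.8),
$$\int_\Omega(K_I^p+K_O^q)\lesssim\int_1^\infty v^{1/2-m}\,dv+\sum_j\big(v_j^{1/2-m}+U_j^{-1/2}\big)<\infty,$$
because $m\ge2$ and $v_j\ge e^{j^2}$.

On every piece the estimates also give $|Df|\le e^{-u}U^C\le e^{-u}u^C$, which is bounded. Since $f$ is continuous and locally Lipschitz off the axis, it is Lipschitz on any ball $B\subset\Omega$ centred on the axis. It maps a diameter of $B$ to $0$ and omits the sequence $y_j\to0$. Composing with a reflection of the target completes the proof of Theorem 1(b). ∎

## References

[Ba] J. M. Ball, Global invertibility of Sobolev functions and the interpenetration of matter, *Proc. Roy. Soc. Edinburgh Sect. A* 88 (1981), 315–328.

[BS1] P. Bella, M. Schäffner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, *Comm. Pure Appl. Math.* 74 (2021), 453–477.

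[BS2] P. Bella, M. Schäffner, Local boundedness for $p$-Laplacian with degenerate coefficients, arXiv:2209.05976.

[DS] S. Dutta, A. Schlömerkemper, Existence of homeomorphic minimizers via mappings of finite distortion in compressible magnetoelasticity, arXiv:2608.13323.

[HeK] J. Heinonen, P. Koskela, Sobolev mappings with integrable dilatations, *Arch. Rational Mech. Anal.* 125 (1993).

[HK] S. Hencl, P. Koskela, *Lectures on Mappings of Finite Distortion*, Lecture Notes in Math. 2096, Springer, 2014.

[HM] S. Hencl, J. Malý, Mappings of finite distortion: Hausdorff measure of zero sets, *Math. Ann.* 324 (2002).

[HR] S. Hencl, K. Rajala, Optimal assumptions for discreteness, *Arch. Ration. Mech. Anal.* 207 (2013), 775–783.

[IM] T. Iwaniec, G. Martin, *Geometric Function Theory and Non-linear Analysis*, Oxford Univ. Press, 2001.

[IS] T. Iwaniec, V. Šverák, On mappings with integrable dilatation, *Proc. Amer. Math. Soc.* 118 (1993), 181–188.

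[KO] L. V. Kovalev, J. Onninen, On invertibility of Sobolev mappings, arXiv:0812.2350.

[Ma] V. Mayer, Uniformly quasiregular mappings of Lattès type, *Conform. Geom. Dyn.* 1 (1997).

[MR] D. Meier, K. Rajala, Mappings of finite distortion on metric surfaces, *Math. Ann.*, published online 2024.

[OZ] J. Onninen, X. Zhong, Mappings of finite distortion: a new proof for discreteness and openness, *Proc. Roy. Soc. Edinburgh Sect. A* 138 (2008), 1097–1102.

[Ra1] K. Rajala, Remarks on the Iwaniec–Šverák conjecture, *Indiana Univ. Math. J.* 59 (2010), 2027–2039.

[Ra2] K. Rajala, Reshetnyak's theorem and the inner distortion, *Pure Appl. Math. Q.* 7 (2011).

[Re] Yu. G. Reshetnyak, Spatial mappings with bounded distortion, *Sibirsk. Mat. Zh.* 8 (1967), 629–658.

[TY] C. J. Titus, G. S. Young, The extension of interiority, with some applications, *Trans. Amer. Math. Soc.* 103 (1962), 329–340.

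[VG] S. K. Vodop'yanov, V. M. Gol'dshtein, Quasiconformal mappings, and spaces of functions with first generalized derivatives, *Sibirsk. Mat. Zh.* 17 (1976), 515–531.

[VM] E. Villamor, J. J. Manfredi, An extension of Reshetnyak's theorem, *Indiana Univ. Math. J.* 47 (1998), 1131–1145.

[Zo] V. A. Zorich, A theorem of M. A. Lavrent'ev on quasiconformal space maps, *Mat. Sb.* 74 (1967).
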